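\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\cut}{\mathrm{cut}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Deterministic Global Minimum Cut Using $O(n\log^2 n)$ Cut Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kenneth-Mordoch recently proved that a global minimum cut of a simple graph with $n$ vertices and minimum degree $\delta$ can be found deterministically with $\tO(\min\{n\delta,n^2/\delta\})$ cut queries.
We give a short, self-contained proof of a stronger bound: $O(n\log^2 n)$ queries suffice for every $\delta$.
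This is optimal up to logarithmic factors.
The algorithm computes no flows. It assigns a weight to every cut, and repeatedly either learns an edge that crosses a noticeable fraction of the weight or sets half of the weight aside.
Its computation between queries takes exponential time.
\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a simple undirected graph with $n\ge2$ vertices and minimum degree $\delta$.
An edge \emph{crosses} a set $S\subseteq V$ if exactly one of its endpoints is in $S$, and $\cut_G(S)$ denotes the number of such edges.
A \emph{global minimum cut} is a set $S\notin\{\emptyset,V\}$ for which $\cut_G(S)$ is smallest.
In the \emph{cut-query model} \cite{RSW18}, an algorithm knows $V$ and learns about $E$ by asking for values $\cut_G(S)$.
Its cost is the number of queries, and all other computation is free.

With randomization, nearly linear cost has been known for some time.
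Rubinstein, Schramm and Weinberg \cite{RSW18} achieved $\tO(n)$ queries, where $\tO$ suppresses powers of $\log n$.
Their bound was extended to weighted graphs in \cite{MN20}, and sharpened to $O(n)$ for simple graphs in \cite{AEGLMN22}.

Deterministic algorithms have lagged behind the $\Omega(n)$ lower bound that follows from communication complexity \cite{HMT88}.
Anand, Saranurak and Wang \cite{ASW25} obtained $\tO(n^{5/3})$ queries.
Kenneth-Mordoch \cite{Ken26} then obtained $\tO(\min\{n\delta,n^2/\delta\})$, which is at most $\tO(n^{3/2})$, and asked whether the randomized bounds can be matched.
For small $\delta$, his proof recovers a Nagamochi--Ibaraki certificate.
For large $\delta$, it uses two results of \cite{ASW25} on dominating sets and solves one flow problem per dominating vertex, by shortcutting augmenting paths while maintaining a spanning forest of the unused edges.
Most recently, Lee \cite{Lee26} reached $\tO(n^{3/2})$ for weighted graphs, using tree cut sparsifiers and two-respecting cuts.
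He also showed that $O(n\log^2 n)$ queries, chosen with full knowledge of the graph, certify the minimum cut value.

We prove the main theorem of \cite{Ken26} without any of these tools, and with one argument for all $\delta$.
The proof needs only binary search, a potential function and a ball-packing argument, and it quotes no outside result.
It also gives a better bound, which answers the question of \cite{Ken26} up to a factor $O(\log^2 n)$.

\begin{theorem}\label{thm:main}
A global minimum cut of a simple $n$-vertex graph can be found deterministically with $O(n\log^2 n)$ cut queries.
In particular, $\tO(\min\{n\delta,n^2/\delta\})$ cut queries suffice.
\end{theorem}

The second statement follows from the first because $n\le\min\{n\delta,n^2/\delta\}$ for $1\le\delta<n$.
(In the degenerate case $\delta=0$, the $n$ singleton queries reveal an isolated vertex.)

\subsection{Future Work}
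\paragraph{Running Time.}
Theorem~\ref{thm:main}, like the theorem of \cite{Ken26}, bounds only the number of queries.
Unlike the flow-based algorithms, ours sums over all subsets of $V$ between queries, and so takes exponential time.
We do not know how to achieve the same query bound in polynomial time.

\paragraph{Weighted Graphs.}
We rely on the fact that $k$ edges at a vertex lead to $k$ distinct neighbors.
The argument therefore does not improve the bound of \cite{Lee26} for weighted graphs.

\section{Global Minimum Cut Algorithm}\label{sec:algorithm}
The algorithm grows a set $H\subseteq E$ of \emph{known} edges, and we call the edges of $E\setminus H$ \emph{unknown}.
We write $\cut_H$ and $\deg_H$ for cut values and degrees in the graph $(V,H)$.
The aim is to learn every edge that crosses a minimum cut with at least two vertices on each side.
Most of the work goes into the following approximate version of this aim.

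\begin{definition}\label{def:settled}
A vertex $v$ is \emph{fresh} if $\deg_H(v)<\deg_G(v)/4$.
A set $S\subseteq V$ is \emph{settled} if there is a set $S'\subseteq V$ with $|S\triangle S'|<\delta/4$ that is crossed by no unknown edge with a fresh endpoint.
\end{definition}

As $H$ grows, the sets of unknown edges and of fresh vertices shrink, so a settled set stays settled.

Here is the idea for settling all small cuts.
Start with a spanning tree as $H$, and give each set $S$ the weight $n^{-\cut_H(S)}$.
The total weight is then $O(1)$, while the weight of a minimum cut never drops below $n^{-\delta}$.
We look for an unknown edge that crosses an $\Omega(\delta/n)$ fraction of the weight.
If our search fails, we show that at least half of the weight lies on settled sets, which we put aside.
Either way the total weight shrinks by a factor $1-\Omega(\delta/n)$, so after $O(n\log n)$ steps every minimum cut has been put aside.
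Section~\ref{sec:settling} turns this into a proof of the next theorem.

\begin{theorem}[Settling Small Cuts]\label{thm:settle}
Given the degrees and a spanning tree of a connected simple graph $G$, one can deterministically find, with $O(n\log^2 n)$ cut queries, a set $H\subseteq E$ of $O(n\log n)$ edges for which every $S$ with $\cut_G(S)\le\delta$ is settled.
\end{theorem}

Several ingredients come from earlier work.
The weighting is an instance of the multiplicative weights method \cite{LW94,AHK12}.
The budget of roughly $n/\delta$ edges for each of $\delta$ units of connectivity is the one used for a single flow in \cite{Ken26}; here it pays for all cuts at once.
As there, it rests on the packing argument behind the $O(n/\delta)$ diameter bound \cite{EPPT89}.
The passage from settled cuts to exact ones is the shaving argument of Kawarabayashi and Thorup \cite{KT19}.
We shave only once and do not trim, as do El-Hayek, Henzinger and Zheng \cite{EHZ26}.

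Apart from reading the degrees, we access $G$ only through the following standard binary search (see \cite{Har08,RSW18}), which is proved in Section~\ref{sec:prelim}.

\begin{lemma}[Edge Search]\label{lem:search}
Given $H\subseteq E$, a set $U\subseteq V$ and a partition $\cP$ of $V$, one can use $O(\log n)$ cut queries to find an edge of $E\setminus H$ that has an endpoint in $U$ and joins two different parts of $\cP$, or to determine that there is none.
Consequently, a maximal spanning forest of $(V,E\setminus H)$ can be found with $O(n\log n)$ cut queries.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Query all degrees and find a maximal spanning forest of $G$.
If $G$ is disconnected, return a component.
Otherwise, compute $H$ by Theorem~\ref{thm:settle}; the words fresh, unknown and settled will refer to this $H$.
Let $Z$ be the set of vertices that are not fresh, and let $H^+$ consist of $H$ and all edges incident to $Z$.
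Since $\sum_{v\in Z}\deg_G(v)\le 8|H|=O(n\log n)$, we can learn $H^+$ by $O(n\log n)$ calls to Lemma~\ref{lem:search}, with $U=Z$ and the partition into singletons.
Finally, find a maximal spanning forest $F$ of $(V,E\setminus H^+)$.
In total this takes $O(n\log^2 n)$ queries.

If no edge of $F$ crosses $S$, then $\cut_G(S)=\cut_{H^+}(S)$, a value we know.
Return the smallest cut among the singletons and the sets $S\notin\{\emptyset,V\}$ that $F$ does not cross.
For correctness, it suffices to show that a minimum cut $S$ with at least two vertices on each side is crossed by no edge outside $H^+$.

Since $\cut_G(S)\le\delta$, the set $S$ is settled. Take $S'$ as in Definition~\ref{def:settled} and put $X=S\triangle S'$.
Suppose that some $x\in X$ is fresh.
Then $x$ has more than $\frac34\deg_G(x)$ unknown edges, and none of them crosses $S'$.
As $G$ is simple, fewer than $\delta/4\le\frac14\deg_G(x)$ of them have their other endpoint in $X$.
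Each of the rest has exactly one endpoint in $X$, and therefore crosses $S$.
So more than half of the edges at $x$ cross $S$, and moving $x$ to the other side gives a smaller cut, a contradiction.
Hence $X\subseteq Z$.
An edge outside $H^+$ is unknown and has both endpoints outside $Z$.
It therefore does not cross $S'$ and does not touch $X$, so it does not cross $S$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}
For disjoint $A,B\subseteq V$, the number of edges between $A$ and $B$ is
\[
\tfrac12\bigl(\cut_G(A)+\cut_G(B)-\cut_G(A\cup B)\bigr).
\]
By subtracting the edges of $H$, we can count the unknown edges between $A$ and $B$ with three queries.

\begin{proof}[Proof of Lemma~\ref{lem:search}]
Give the parts of $\cP$ distinct labels of $\lceil\log_2 n\rceil$ bits, and give each vertex the label of its part.
For a position $i$ and a bit $b$, let $A$ be the set of vertices of $U$ whose $i$th bit is $b$, and let $B$ be the set of vertices of $V$ whose $i$th bit is $1-b$.
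The edges we seek are exactly the unknown edges between $A$ and $B$, over all $O(\log n)$ choices of $(i,b)$.
Count them for each choice.
If some count is positive, repeatedly halve $A$ and then $B$, always keeping a half with positive count, until both are singletons.

To build the forest, start with no edges and repeatedly add the edge found for $U=V$ and the partition into current components.
This takes at most $n$ searches.
\end{proof}

\section{Settling All Small Cuts}\label{sec:settling}
Put $\eps=\delta/(60n)$.
Given a probability distribution on sets $S\subseteq V$, define
\[
p(u,v)=\Pr\bigl[S\text{ contains exactly one of }u,v\bigr],
\qquad
B(u)=\{v\in V: p(u,v)\le\eps\}.
\]
The function $p$ is symmetric, has $p(u,u)=0$, and satisfies the triangle inequality.
The following lemma concerns only the distribution, and does not involve the edges of $G$.

\begin{lemma}\label{lem:partition}
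Let $U\subseteq V$ be such that $|B(u)|\ge\delta/2$ for all $u\in U$.
Then there is a partition $\cP$ of $V$ such that
\begin{enumerate}
\item[(i)] for each $u\in U$, the ball $B(u)$ lies within one part, and
\item[(ii)] with probability at least $1/2$, there is a union of parts $S'$ with $|S\triangle S'|<\delta/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a maximal set $R\subseteq U$ whose balls are pairwise disjoint, so that $|R|\le 2n/\delta$.
We assign a center $c(v)$ to every vertex $v$.
If $v\in B(u)$ for some $u\in U$, then by maximality $B(u)$ meets the ball of a vertex of $R$, so we can choose $c(v)\in R$ with $p(v,c(v))\le3\eps$.
For all other $v$, set $c(v)=v$.

Join two vertices of $R$ when their $p$-distance is at most $7\eps$, and let $T$ be a maximal spanning forest of this auxiliary graph.
Define $\cP$ by placing $v$ and $w$ in the same part when $c(v)$ and $c(w)$ are equal or connected in $T$.
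If $u\in U$ and $v\in B(u)$, then $c(u),c(v)\in R$ and $p(c(u),c(v))\le3\eps+\eps+3\eps$, so $u$ and $v$ share a part.
This proves (i).

For (ii), let $S'=\{v:c(v)\in S\}$.
This is a union of parts unless an edge of $T$ crosses $S$, which has probability at most $7\eps|R|\le 7/30$.
Moreover,
\[
\mathbb{E}\,|S\triangle S'|=\sum_{v\in V}p(v,c(v))\le3\eps n=\delta/20,
\]
so $\Pr[\,|S\triangle S'|\ge\delta/4\,]\le1/5$ by Markov's inequality.
The two failure probabilities add up to less than $1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:settle}}
\begin{proof}
Initially, $H$ is the given spanning tree and $\cA$ is the family of all subsets of $V$.
Define
\[
\Phi=\sum_{S\in\cA}n^{-\cut_H(S)}.
\]
While $\Phi\ge n^{-\delta}$, perform the following iteration.
Let $U$ be the set of fresh vertices, and define $p$ and $B(\cdot)$ from the distribution that gives each $S\in\cA$ probability $n^{-\cut_H(S)}/\Phi$.
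These are explicit functions of $H$ and $\cA$, so computing them needs neither queries nor randomness.
\begin{enumerate}
\item If some $u\in U$ has $|B(u)|<\delta/2$, find an unknown edge from $u$ to $V\setminus B(u)$ and add it to $H$.
One exists because $u$ has more than $3\delta/4$ unknown edges and $G$ is simple.
To find it, apply Lemma~\ref{lem:search} to the set $\{u\}$ and the partition $\{B(u),V\setminus B(u)\}$.
\item Otherwise, let $\cP$ be the partition from Lemma~\ref{lem:partition}, and apply Lemma~\ref{lem:search} to $U$ and $\cP$.
If it finds an edge, add that edge to $H$.
\item If it finds none, remove from $\cA$ every set that differs from a union of parts of $\cP$ in fewer than $\delta/4$ vertices.
\end{enumerate}

We first check correctness.
In case 3, no unknown edge with a fresh endpoint crosses a union of parts.
So every set removed from $\cA$ is settled, and it stays settled.
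When the loop ends, a set $S$ with $\cut_G(S)\le\delta$ has $n^{-\cut_H(S)}\ge n^{-\delta}>\Phi$.
Thus it is no longer in $\cA$, and is settled.

It remains to count the iterations.
An edge $uv$ added in case 1 has $p(u,v)>\eps$ by construction, and the same holds in case 2 by Lemma~\ref{lem:partition}(i).
Adding it divides by $n$ the weight of every set it crosses, and so multiplies $\Phi$ by
\[
1-(1-1/n)\,p(u,v)\le1-\eps/2.
\]
Case 3 multiplies $\Phi$ by at most $1/2\le1-\eps/2$, by Lemma~\ref{lem:partition}(ii).
Each subset of the edges of a spanning tree is the set of crossing tree edges for exactly two sets $S$, so initially $\Phi=2(1+1/n)^{n-1}<6$.
The number of iterations is therefore at most
\[
1+\frac{2}{\eps}\ln(6n^{\delta})=1+\frac{120n}{\delta}\,(\ln6+\delta\ln n)=O(n\log n).
\]
Each iteration makes $O(\log n)$ queries and adds at most one edge to $H$, which gives both bounds.
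\end{proof}

\end{document}
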